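\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\Ent}{\mathcal H}
\newcommand{\Tm}{T_{\rm max}}
\newcommand{\Ac}{A_{\rm crit}}

\begin{document}
\title{Generic finite-time blow-up for the fully parabolic Keller--Segel system above the instability threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the fully parabolic Keller--Segel system in a smooth bounded planar domain or on a square torus, without symmetry or smallness assumptions. For every mass outside a discrete set, we prove that each solution either blows up in finite time or converges to a steady state. We then show that finite-time blow-up is the typical outcome at large mass: it occurs on an open dense set of initial data, and almost surely for every nondegenerate Gaussian measure. On the torus the threshold is sharp, and it is exactly the density at which the constant equilibrium loses stability.
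\end{abstract}

\section{Introduction}
Keller and Segel \cite{KS} explained the onset of aggregation in slime molds as an instability of the uniform state. The minimal form of their model is
\begin{equation}\label{KS}
\partial_tb-\Delta b=-\nabla\cdot(b\nabla a),\qquad\qquad \tau\partial_ta-\Delta a=b-\gamma a,
\end{equation}
with cell density $b$, signal $a$, and parameters $\tau>0$, $\gamma\ge0$. Nanjundiah \cite{Na} suggested that the instability ends in a collapse of the cells into points, and Childress and Percus \cite{CP} predicted that in two dimensions this requires a large enough mass.

The onset of the instability is well understood. For $\tau=\gamma=1$ in $\R^d$, Ahn, Kim and Kim \cite{AKK} proved that $(A,A)$ is nonlinearly stable for $A\le1$ and unstable for $A>1$; see also \cite{CKKW,GH}. The instability results follow special solutions until they leave a small neighborhood of the equilibrium. Bounded and periodic domains, other steady states, and large data are proposed in \cite{AKK} for further study.

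Much less is known about the outcome. In a smooth bounded planar domain, solutions of mass $M<4\pi$ are bounded \cite{NSY}, and bounded solutions converge \cite{FLP}. For $M>4\pi$ with $M\notin4\pi\Z$, Horstmann and Wang \cite{HW} and Senba and Suzuki \cite{SS} found unbounded solutions, leaving open whether the blow-up time is finite. For radial solutions, finite-time blow-up was constructed in \cite{HV} and derived from low energy in \cite{W13,Mi,LZ}. Winkler \cite{W13} also showed that in dimensions $d\ge3$, radial blow-up data are dense in a topology weak enough to allow the insertion of a sharp peak.

For the parabolic-elliptic model, Winkler \cite{W19} suggested that global existence is exceptional at large mass. The result closest to ours is that of Choi and Seo \cite{CS}. For that model in two dimensions, they proved that at large mass an open dense set of data blows up in finite \emph{or infinite} time. They also showed that the steady states of \eqref{KS} are unstable at large mass, and left generic singularity formation for \eqref{KS} open.

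Our aim is to settle this problem in its finite-time form. This first requires deciding, for arbitrary data, between finite and infinite blow-up time.

Let $\Omega$ be a smooth bounded domain in $\R^2$, with Neumann conditions, or the torus $\T^2_L=(\R/L\Z)^2$. Write $\bar\phi$ for the mean of $\phi$. The mean density $A=\bar b>0$ and the mass $M=A|\Omega|$ are conserved. In terms of $n=b-A$ and $c=a-\bar a$, the system becomes
\begin{equation}\label{eq}
\left\{\begin{aligned}
&\partial_tn-\Delta(n-Ac)=-\nabla\cdot(n\nabla c),\\
&\tau\partial_tc+(\gamma-\Delta)c-n=0,\\
&(n,c)(\cdot,0)=z_0,
\end{aligned}\right.\qquad x\in\Omega,\ t>0.
\end{equation}
We always write $b=A+n$ and $z=(n,c)$. The free energy is
\[
\F(z)=\int_\Omega\Big(b\ln b-bc+\tfrac12|\nabla c|^2+\tfrac\gamma2c^2\Big).
\]
Our only condition on the mass is
\begin{equation}\label{NR}
M\notin4\pi\Z\ \text{ if $\Omega$ is a domain},\qquad M\notin8\pi\Z\ \text{ if }\Omega=\T^2_L.
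\end{equation}
Let $X$ be the space of pairs in $(H^2\times H^3)(\Omega)$ with zero means and zero normal derivatives. Let $Z$ be any separable Banach space that is continuously and densely embedded in $X$. Examples are $X$ itself and, on the torus, the mean-zero pairs in $H^s\times H^{s+1}$ with $s\ge2$. The open subsets on which $\min b>0$ are denoted by $X_+$ and $Z_+$.

\begin{definition}
A steady state $z\in X_+$ of \eqref{eq} is \emph{linearly unstable} if the form
\[
q(\phi)=\int_\Omega\big(|\nabla\phi|^2+\gamma(\phi-\bar\phi)^2-b\phi^2\big)+\frac1M\Big(\int_\Omega b\phi\Big)^2
\]
takes a negative value on $H^1(\Omega)$. A subset of $Z$ is \emph{negligible} if it is meagre and is a null set for every Gaussian measure on $Z$ with full support.
\end{definition}

The paper makes three contributions.
\begin{itemize}
\item {\bf Finite-time blow-up versus convergence}. Every solution does one or the other. In particular, there is no infinite-time blow-up.
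\item {\bf Genericity of collapse}. At large mass, the data of global solutions form a nowhere dense negligible set, in topologies that control the density uniformly.
\item {\bf A sharp threshold}. On the square torus, collapse becomes generic exactly when the constant state becomes linearly unstable. In the critical case, arbitrarily small perturbations already collapse.
\end{itemize}
Unless stated otherwise, the constants $C$ and those implied by $\lesssim$ depend only on $\Omega,A,\tau,\gamma$. We write $\|\cdot\|_p$ for the $L^p$ norm, $B_\rho=B(0,\rho)$, $\ln_+=\max\{\ln,0\}$, and $\Gamma(x)=-\frac1{2\pi}\ln|x|$.

The first result applies to all initial data.

\begin{theorem}\label{thm1}
Assume \eqref{NR} and let $z_0\in X_+$. Then either the solution of \eqref{eq} blows up in finite time,
\[
\Tm<\infty,\qquad\limsup_{t\nearrow\Tm}\|b(\cdot,t)\|_\infty=\infty,
\]
or it is global and converges in $X$ to a steady state as $t\to\infty$.
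\end{theorem}

\begin{remark}
Thus every unbounded solution blows up in finite time, whatever its energy. This includes the solutions of \cite{HW,SS}. Some condition like \eqref{NR} is to be expected: for the parabolic-elliptic model on a disk, infinite-time blow-up does occur at $M=4\pi$ \cite{CS}.
\end{remark}

The second result describes typical data.

\begin{theorem}\label{thm2}
Assume \eqref{NR}.
\begin{enumerate}
\item[(i)] For all $z_0\in Z_+$ outside a negligible set, the solution blows up in finite time or converges to a steady state that is not linearly unstable.
\item[(ii)] Let $E\in(-\infty,\infty]$, and suppose that all steady states with $\F<E$ are linearly unstable. Then $\{z_0\in Z_+:\F(z_0)<E,\ \Tm=\infty\}$ is negligible and nowhere dense in $Z$.
\end{enumerate}
\end{theorem}

We say that \emph{collapse is generic} in an open subset of $Z_+$ if all its elements, outside a nowhere dense negligible set, blow up in finite time. The last result gives explicit thresholds.

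\begin{theorem}\label{thm3}
Assume \eqref{NR}.
\begin{enumerate}
\item[(i)] Let $\Omega=\T^2_L$ and $\Ac=\gamma+4\pi^2/L^2$.
\begin{itemize}
\item If $A<\Ac$, the constant state $z=0$ is asymptotically stable in $X$.
\item If $A>\Ac$, collapse is generic in $Z_+$.
\item If $A=\Ac$, collapse is generic in $Z_+\cap\{\F<\F(0)\}$. The set $\{\F<\F(0)\}$ contains data that are arbitrarily small in every Sobolev norm.
\end{itemize}
\item[(ii)] Let $\Omega$ be a smooth bounded domain. If $M\ge\gamma|\Omega|+8\pi$, collapse is generic in $Z_+$. If $\Omega$ is a disk and $\gamma=0$, the same holds for $M>4\pi$.
\end{enumerate}
\end{theorem}

\begin{remark}
Take $\tau=\gamma=1$, $d\ge2$ and $A>1$, the unstable regime of \cite{AKK}. Choose $L$ with $A>1+4\pi^2/L^2$ and $AL^2\notin8\pi\Z$, and regard solutions on $\T^2_L$ as functions on $\R^d$. Then $(A,A)$ has periodic perturbations of mean zero, arbitrarily small in any $C^k(\R^d)$, that blow up in finite time.
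\end{remark}

We now outline the proofs. In the radial theory one bounds $-\F$ at each instant by a sublinear function of the dissipation \cite{W13}; see \cite{MLL} for logarithmic bounds. Without symmetry, such an inequality should not be expected once there is enough mass for two peaks. Heuristically, two nearby peaks have very negative energy, but if they are thin enough, their signal resists motion so strongly that they hardly dissipate.

We get around this by using the cells \emph{outside} the peaks. By \eqref{NR}, not all of the mass can be concentrated. An argument in the spirit of Nash and Moser \cite{Nash,Mo} turns the remainder into a bound on $1/b$ over a short time interval. That bound limits how thin a peak can be, and then the energy can be bounded below. This is carried out in Section~\ref{S3}.

Sections~\ref{S4} and~\ref{S5} adapt the scheme of Choi and Seo \cite{CS} to the parabolic system. We take from them the use of the conformal test functions of \cite{Her,LY} and the least-energy argument. The use of backward uniqueness to pull back thin sets goes back to Henry \cite{Hen}.

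\section{Preliminary}
We begin with the local theory. System \eqref{eq} is a semilinear parabolic equation whose nonlinearity is a polynomial map from $X$ to $H^1\times H^2$, so \cite[Chapter~3]{Hen} applies. Part (ii) below follows from the usual fixed point estimate in $L^2\times W^{1,4}$ and bootstrapping; compare \cite[Section~3]{BBTW}. We omit these standard arguments.

\begin{lemma}\label{LWP}
(i) Each $z_0\in X_+$ has a unique maximal solution $S_tz_0$ in $C([0,\Tm);X_+)$, and it is smooth for $t>0$. The map $S_t$ is $C^1$ on the open set $\{\Tm>t\}$. If $\Tm<\infty$, then $b$ is unbounded.

(ii) For each $K$ there is $t_K\in(0,1]$ such that $\|b_0\|_2+\|c_0\|_{H^2}\le K$ implies $\Tm>2t_K$ and $\|S_tz_0\|_{C^4}\le C(K)$ for $t\in[t_K,2t_K]$.
\end{lemma}

The bound $|\phi(x)-\bar\phi|\lesssim\int|x-y|^{-1}|\nabla\phi(y)|\,dy$ and Young's convolution inequality give
\begin{equation}\label{Sob}
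\|\phi-\bar\phi\|_p\lesssim\sqrt p\,\|\nabla\phi\|_{2p/(p+1)},\qquad\|\phi\|_p\lesssim\sqrt p\,\|\phi\|_{H^1}\qquad(p\ge2).
\end{equation}
We also use the logarithmic Hardy--Littlewood--Sobolev inequality \cite{CaL} in the following form. If $f\ge0$ is bounded and compactly supported in $\R^2$, with mass $m\le2M$, then
\begin{equation}\label{HLS}
\frac12\iint\Gamma(x-y)f(x)f(y)\le\frac m{8\pi}\int f\ln_+f+Cm.
\end{equation}

A \emph{state} is a smooth element of $X_+$. For a state, put $\mu=\ln b-c$, $r=\Delta c-\gamma c+b-A$, and
\[
\D=\int_\Omega b|\nabla\mu|^2+\frac1\tau\int_\Omega r^2,\qquad D=2+\D,\qquad\Ent=1+\int_\Omega b\ln_+b.
\]
Along solutions, $\frac d{dt}\F=-\D$. On mean-zero functions, $(\gamma-\Delta)^{-1}$ maps $L^1$ to $L^2$. Hence every state satisfies
\begin{equation}\label{ell}
-\Delta c=b+g,\qquad\|c\|_2^2+\|g\|_2^2\lesssim D,
\end{equation}
with $g=-A-\gamma c-r$. In particular, $\Delta c\le|g|$.

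We treat the boundary by reflection. Fix finitely many conformal charts $\varphi$ with values in $\overline\Omega$, smooth and nondegenerate up to the boundary. Each is defined on $\overline{B_3}$, or on its upper half with the diameter mapped into $\partial\Omega$. We require that the images of $B_1$, or of its upper half, form a relatively open cover of $\overline\Omega$. In a chart set
\[
u=|\varphi'|^2\,b\circ\varphi,\qquad v=c\circ\varphi.
\]
In a boundary chart, extend both evenly under the reflection $x\mapsto x^*$. Put $u=0$ outside $B_3$. On $B_3$ the function $u$ is positive and Lipschitz, and \eqref{ell} gives
\begin{equation}\label{chart}
\int u\le2M,\qquad\int_{B_3}\big(|\Delta v+u|^2+u|\nabla(\ln u-v)|^2\big)\lesssim D.
\end{equation}
By interior elliptic regularity,
\begin{equation}\label{rep}
v=\Gamma*u+\omega,\qquad\|\omega\|_{H^2(B_2)}\lesssim\sqrt D.
\end{equation}
Finally, let $\xi$ be a Lipschitz vector field supported in $B_2$, and put
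\[
K_\xi(x,y)=\frac{(\xi(x)-\xi(y))\cdot(x-y)}{|x-y|^2}.
\]
Multiply $\nabla u=u\nabla v+u\nabla(\ln u-v)$ by $\xi$, integrate, and symmetrize as in \cite{SS2}. This gives the virial identity
\begin{equation}\label{vir}
\frac1{4\pi}\iint K_\xi(x,y)u(x)u(y)-\int u\,\nabla\cdot\xi=\int u\,\xi\cdot\big(\nabla\omega+\nabla(\ln u-v)\big).
\end{equation}

\section{Global Solutions: Proof of Theorem~\ref{thm1}}\label{S3}
From now on we assume \eqref{NR}.

\subsection{A Priori Estimates}
The first four lemmas concern an arbitrary state and do not use the evolution.

\begin{lemma}\label{eps}
There is $\varepsilon_0\in(0,1)$ such that, in any chart, if $B(x,2\rho)\subset B_3$ and $\int_{B(x,2\rho)}u\le\varepsilon_0$, then
\[
\int_{B(x,\rho)}\big(u^2+|\nabla\sqrt u|^2\big)\lesssim D+\rho^{-2}.
\]
\end{lemma}
\begin{proof}
Let $\chi$ be a cut-off between the two disks. We have
\[
u|\nabla(\ln u-v)|^2=4|\nabla\sqrt u|^2+u|\nabla v|^2-2\nabla u\cdot\nabla v.
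\]
Integration by parts and \eqref{chart} give
\[
2\int\chi^2\nabla u\cdot\nabla v\le3\int\chi^2u^2+\int\chi^2u|\nabla v|^2+4\int u|\nabla\chi|^2+CD.
\]
Hence $\int\chi^2|\nabla\sqrt u|^2\le\int\chi^2u^2+C(D+\rho^{-2})$. On the other hand, the Sobolev inequality gives
\[
\int\chi^2u^2\lesssim\|\nabla(\chi u)\|_1^2\lesssim\varepsilon_0\int\chi^2|\nabla\sqrt u|^2+\rho^{-2}.
\]
The claim follows for small $\varepsilon_0$.
\end{proof}

The next lemma says that some of the mass is not concentrated. Condition \eqref{NR} enters the paper only through this lemma. The proof is in Appendix~\ref{A1}.

\begin{lemma}\label{res}
Every state satisfies $\int_\Omega\min\{b,1\}\gtrsim D^{-5}$.
\end{lemma}

Very negative energy forces the dissipation or the entropy to be exponentially large. This is proved in Appendix~\ref{A2}.

\begin{lemma}\label{logE}
Every state satisfies $-\F\lesssim\ln(D\Ent)$.
\end{lemma}

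The entropy, in turn, is controlled as soon as $1/b$ is.

\begin{lemma}\label{ent}
Let $N=\|1/b\|_{H^1}$. Every state satisfies $\Ent\lesssim\max\{\F,0\}+(DN)^2$.
\end{lemma}
\begin{proof}
Jensen's inequality gives $N\gtrsim1$. By \eqref{Sob} and H\"older's inequality, for $p\ge2$,
\[
\|\mu-\bar\mu\|_p\lesssim\sqrt p\,\|\sqrt b\,\nabla\mu\|_2\,\|1/b\|_p^{1/2}\lesssim p^{3/4}\sqrt{DN}.
\]
Summing the exponential series, we get $\int e^{2|\mu-\bar\mu|}\le\exp(C(DN)^2)$. Since $\bar c=0$, we also have $-\bar\mu=\overline{\ln(1/b)}\lesssim N$. Apply the inequality $\int b\psi\le\int b\ln(b/M)+M\ln\int e^\psi$ with $\psi=2|\mu-\bar\mu|$. This yields
\[
-\int b\mu\le\tfrac12\Ent+C(DN)^2.
\]
Next, $\int(|\nabla c|^2+\gamma c^2)=\int bc-\int rc$, and $|\int rc|\lesssim D$ by \eqref{ell}. Therefore
\[
2\F=\int b\ln b+\int b\mu+O(D).
\]
Since $\Ent\le\int b\ln b+C$, the last two displays prove the lemma.
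\end{proof}

We shall twice use an elementary fact. Let $y\ge0$ be $C^1$ and nonincreasing on a compact interval, and let $p>1$. Suppose that $y\le K(1+|y'|)^{1/p}+K'$ on a subset of measure at least $\ell$. Then at the right endpoint
\begin{equation}\label{ode}
y\le C_p\big(K+K'+(K^p/\ell)^{1/(p-1)}\big).
\end{equation}
Indeed, if $y\ge4(K+K')$ throughout, then $-y'\ge\frac12(y/2K)^p$ on that subset, and we integrate $(y^{1-p})'$.

The following proposition is the central estimate. What matters is that the exponent $\frac32$ is less than $2$.

\begin{proposition}\label{win}
Let $\Lambda\ge1$ and $J=[t_0,t_1]\subset(0,\Tm)$, with $t_1=t_0+1/\Lambda$. If a solution satisfies $\int_J\D\,dt\le\Lambda$, then at some time in $J$
\[
D\lesssim\Lambda^2\qquad\text{and}\qquad\|1/b\|_{H^1}\le\exp(C\Lambda^{3/2}).
\]
\end{proposition}
\begin{proof}
We have $\int_JD\le3\Lambda$ and $\int_J\sqrt D\le\sqrt3$. Call a time \emph{good} if $D\le48\Lambda^2$. The other times have measure at most $1/(16\Lambda)$. Split $J$ into consecutive thirds $J_1,J_2,J_3$, and put
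\[
f=1/b,\qquad w=\ln(1+f).
\]

\emph{Step 1: a Poincar\'e inequality at good times.} We have $\frac12\min\{b,1\}\le e^{-w}\le1$. By Lemma~\ref{res}, at a good time there is a set $U$ with $|U|\gtrsim\Lambda^{-10}$ on which $w\le C+10\ln\Lambda$. Then $\bar w\le\sup_Uw+|U|^{-1/80}\|w-\bar w\|_{80}$, so
\begin{equation}\label{anchor}
\|w\|_{H^1}\lesssim\Lambda^{1/8}(1+\|\nabla w\|_2).
\end{equation}

\emph{Step 2: a bound on $w$.} Let $I=\int(1+b)w$, so that $\int w\le I\le\int w+|\Omega|$. The second derivative of $(1+b)\ln(1+1/b)$ is $b^{-2}(1+b)^{-1}$. The equation for $b$ and the bound $\Delta c\le|g|$ therefore give
\[
I'+\int(1+b)|\nabla w|^2=\int w\Delta c\lesssim\sqrt D\,(I+\|\nabla w\|_2).
\]
Thus $I'+\frac12\|\nabla w\|_2^2\lesssim D+\sqrt D\,I$. By Gr\"onwall's inequality,
\[
y(t):=\int_t^{t_1}\|\nabla w\|_2^2\,ds\lesssim I(t)+\Lambda\qquad(t\in J).
\]
At good times, \eqref{anchor} turns this into $y\lesssim\Lambda^{1/8}(1+|y'|)^{1/2}+\Lambda$. By \eqref{ode} with $\ell=1/(8\Lambda)$, we have $y\lesssim\Lambda^{5/4}$ at the end of $J_1$.

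Hence $\|\nabla w\|_2^2\lesssim\Lambda^{9/4}$ on $J_2\cup J_3$, outside a set of measure $1/(16\Lambda)$. Using \eqref{anchor} again, we conclude that on $J_2\cup J_3$, outside a set of measure $1/(8\Lambda)$,
\begin{equation}\label{vg}
D\lesssim\Lambda^2,\qquad\|w\|_{H^1}\lesssim\Lambda^{5/4}.
\end{equation}

\emph{Step 3: a bound on $f$.} In the same way,
\[
\frac d{dt}\|f\|_2^2+6\|\nabla f\|_2^2=3\int f^2\Delta c\lesssim\sqrt D\,\|f\|_4^2\lesssim\sqrt D\,\|f\|_2\|f\|_{H^1}.
\]
Put $Y=\ln(A^2\,\overline{f^2})$ and $R=\|\nabla f\|_2^2/\|f\|_2^2$. Then $Y\ge0$ by Jensen's inequality, and $Y'+R\lesssim D$. Hence
\[
\tilde y(t):=\int_t^{t_1}R\,ds\le Y(t)+C\Lambda.
\]
The set $\{f^2\ge\frac12\overline{f^2}\}$ carries at least half of $\int f^2$. Its measure is therefore at least $\frac14\|f\|_2^4/\|f\|_4^4\gtrsim(1+R)^{-1}$. On this set $w\ge Y/2-C$. So, whenever \eqref{vg} holds,
\begin{equation}\label{YR}
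Y\lesssim1+\|w\|_{12}(1+R)^{1/12}\lesssim\Lambda^{5/4}(1+R)^{1/12}.
\end{equation}
Now \eqref{ode} with $p=12$ gives $\tilde y\lesssim\Lambda^{16/11}\le\Lambda^2$ at the end of $J_2$. Consequently, there is a time in $J_3$ at which \eqref{vg} holds and $R\lesssim\Lambda^3$. At that time $Y\lesssim\Lambda^{3/2}$ by \eqref{YR}. Since $\|f\|_{H^1}^2\lesssim e^Y(1+R)$, the proof is complete.
\end{proof}

The last ingredient is a standard consequence of the \L ojasiewicz--Simon inequality; compare \cite{FLP,CS}. A proof is included in Appendix~\ref{A3}.

\begin{lemma}\label{trap}
Let $z_*$ be a steady state. All steady states near $z_*$ in $X$ have energy $\F(z_*)$. Moreover, for each $\varepsilon>0$ there is $\delta>0$ with the following property. If $\|z_0-z_*\|_X<\delta$ and $\F(S_tz_0)\ge\F(z_*)$ for all $t<\Tm$, then $\Tm=\infty$ and $\|S_tz_0-z_*\|_X\le\varepsilon$ for all $t\ge0$.
\end{lemma}

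\subsection{Main Proofs}
By Lemma~\ref{LWP}, it suffices to show that a solution with $\Tm=\infty$ converges. We write $\F(t)$ for its energy.

\subsubsection{Lower Bound for the Energy.}
Suppose that $\F(t_0)\le0$ and that the hypothesis of Proposition~\ref{win} holds. At the time given there, Lemma~\ref{ent} yields $\ln\Ent\lesssim\Lambda^{3/2}$. Lemma~\ref{logE} and the monotonicity of $\F$ then give
\begin{equation}\label{key}
-\F(t_0)\le C_1\Lambda^{3/2}.
\end{equation}
We claim that $\F(t)>-2C_1$ for all $t>0$. If this fails at $t_0$, define recursively
\[
e_j=-\F(t_j),\qquad\Lambda_j=(e_j/2C_1)^{2/3}\ge1,\qquad t_{j+1}=t_j+1/\Lambda_j.
\]
Inequality \eqref{key} is false for $(t_j,\Lambda_j)$. So the dissipation on $[t_j,t_{j+1}]$ exceeds $\Lambda_j$, that is, $e_{j+1}\ge e_j+\Lambda_j$. It follows that $e_{j+1}^{1/3}-e_j^{1/3}\gtrsim1$, and hence $\Lambda_j\gtrsim(j+1)^2$. Thus the times $t_j$ stay bounded while $\F(t_j)\to-\infty$. This is impossible for a global solution, and the claim follows. In particular,
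\begin{equation}\label{fin}
\int_0^\infty\D\,dt<\infty.
\end{equation}

\subsubsection{Convergence to a Steady State.}\label{conv}
By \eqref{fin}, Proposition~\ref{win} applies with $\Lambda=1$ for all large $t_0$. Together with Lemma~\ref{ent}, it gives times $s_k\to\infty$ at which $D+\Ent$ is bounded. The densities at these times are uniformly integrable, so Lemma~\ref{eps} applies with a fixed radius. With \eqref{ell}, we obtain $\|b(s_k)\|_2+\|c(s_k)\|_{H^2}\le K$ for some $K$.

By Lemma~\ref{LWP}, the solution is bounded in $C^4$ on the intervals $[s_k+t_K,s_k+2t_K]$. By \eqref{fin}, we can choose times in these intervals at which $\D\to0$. Along a subsequence, the solution at these times converges in $C^3$ to some $z_*$. Since $\|\nabla b-b\nabla c\|_1^2\le M\D$, the limit satisfies $r=0$ and $b=Me^c/\int e^c$. So it is a steady state in $X_+$.

The energy decreases to $\F(z_*)$. Lemma~\ref{trap} now shows that $S_tz_0\to z_*$ in $X$. \qed

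\begin{remark}\label{levels}
Apply the bounds of Section~\ref{conv} to stationary solutions. They show that, for each $E<\infty$, the steady states with $\F\le E$ form a compact subset of $X_+$. By Lemma~\ref{trap}, $\F$ takes only finitely many values on this set.
\end{remark}

\section{Generic Solutions: Proof of Theorem~\ref{thm2}}\label{S4}
\subsection{A Priori Estimates}
We first compare two orbits that stay near an unstable steady state.

\begin{lemma}\label{cone}
Let $z_*$ be a linearly unstable steady state. There are a closed neighborhood $\mathcal B$ of $z_*$ in $X$ and a nonempty open cone $\mathcal C=-\mathcal C\subset X\setminus\{0\}$ with the following property. No two points of the closed set
\[
W=\{z:S_jz\in\mathcal B\text{ for }j=0,1,2,\dots\}
\]
differ by an element of $\mathcal C$.
\end{lemma}
\begin{proof}
Let $b$ be the density of $z_*$, and let $\mathcal K=-\nabla\cdot(b\nabla\,\cdot)$ with Neumann conditions. The linearization at $z_*$ is
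\[
\mathcal L(\tilde n,\tilde c)=\big(-\mathcal K(\tilde n/b-\tilde c),\ \tau^{-1}(\Delta\tilde c-\gamma\tilde c+\tilde n)\big).
\]
Minimize
\[
\int\big(\tilde n^2/b-2\tilde n\tilde c+|\nabla\tilde c|^2+\gamma\tilde c^2\big)
\]
over mean-zero pairs in $L^2\times H^1$ with $\int(\tilde n\,\mathcal K^{-1}\tilde n+\tau\tilde c^2)=1$. By compactness the minimum, say $-\sigma$, is attained. The Euler--Lagrange equations say that the minimizer is a smooth eigenfunction of $\mathcal L$ with eigenvalue $\sigma$. For $\tilde n=b(\phi-M^{-1}\int b\phi)$ and $\tilde c=\phi-\bar\phi$, the form equals $q(\phi)$. Hence $\sigma>0$.

The operator $T=DS_1(z_*)=e^{\mathcal L}$ is compact. Let $P\ne0$ be its spectral projection for the eigenvalues of modulus greater than one. Choose $1<\alpha<\beta$ and an equivalent norm such that
\[
|\zeta|=\max\{|P\zeta|,|(1-P)\zeta|\},\qquad|TP\zeta|\ge\beta|P\zeta|,\qquad|T(1-P)\zeta|\le\alpha|(1-P)\zeta|.
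\]
Let $\mathcal C=\{|P\zeta|>|(1-P)\zeta|\}$. Take for $\mathcal B$ a small closed ball on which $S_1-T$ has Lipschitz constant less than $(\beta-\alpha)/2$. If $z,z'\in\mathcal B$ and $z-z'\in\mathcal C$, then $S_1z-S_1z'\in\mathcal C$ and $|S_1z-S_1z'|\ge\frac{\alpha+\beta}2|z-z'|$. Iterating, we see that $z$ and $z'$ cannot both belong to $W$.
\end{proof}

\begin{lemma}\label{range}
If $z_0\in X_+$ and $0<t_1<\Tm$, then $DS_{t_1}(z_0)$ has dense range in $X$.
\end{lemma}
\begin{proof}
Let $U(t,s)$ be the evolution operator of the linearization along the solution, and let $\ell\in X^*$ annihilate the range of $U(t_1,0)$. By parabolic smoothing, $\zeta(t)=U(t_1,t)^*\ell$ is given for $t<t_1$ by a pair $(\phi,\psi)$ of mean-zero functions. It solves the adjoint Neumann problem
\[
-\partial_t\phi=\Delta\phi+\nabla c\cdot\nabla\phi-\overline{\nabla c\cdot\nabla\phi}+\tau^{-1}\psi,\qquad
-\partial_t\psi=\tau^{-1}(\Delta-\gamma)\psi-\nabla\cdot(b\nabla\phi),
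\]
and $\zeta(0)=0$.

Let $\mathsf H$ be the space of mean-zero pairs in $H^1\times L^2$. The operator $\mathsf A=\operatorname{diag}(-\Delta,-\tau^{-1}\Delta)$ is positive and self-adjoint in $\mathsf H$, and $\|\mathsf A^{1/2}\zeta\|_{\mathsf H}$ is equivalent to the $H^2\times H^1$ norm. Since $(b,c)$ is bounded in $H^2\times H^3$ on $[0,t_1]$, we have
\[
\|-\partial_t\zeta+\mathsf A\zeta\|_{\mathsf H}\le C(z_0,t_1)\|\mathsf A^{1/2}\zeta\|_{\mathsf H}.
\]
Also, $\zeta$ lies in $C([0,t];D(\mathsf A^{1/2}))\cap L^2(0,t;D(\mathsf A))$ for each $t<t_1$. By the backward uniqueness theorem of Bardos and Tartar \cite{BT}, a function with these two properties that vanishes at $t=0$ vanishes on $[0,t_1)$. Letting $t\nearrow t_1$ gives $\ell=0$.
\end{proof}

\subsection{Main Proofs}
\subsubsection{Convergence to Unstable States Is Negligible.}\label{null}
Let $W$ and $\mathcal C$ be as in Lemma~\ref{cone}, let $j\ge1$, and put
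\[
W_j=\{z_0\in Z_+:\Tm>j,\ S_jz_0\in W\}.
\]
Fix a dense subset $Z_0$ of $Z$ and a point $z_0\in W_j$. By Lemma~\ref{range}, there is $h\in Z_0$ with $DS_j(z_0)h\in\mathcal C$. For $z$ in a small ball $O\subset Z$ around $z_0$, the vectors $DS_j(z)h$ lie in a fixed ball contained in $\mathcal C$. Hence $S_j(z+sh)-S_jz\in\mathcal C$ whenever $z,z+sh\in O$ and $s\ne0$. By Lemma~\ref{cone},
\begin{equation}\label{line}
\text{every line parallel to $h$ meets $O\cap W_j$ at most once.}
\end{equation}
The set $W_j$ is relatively closed in an open set, so \eqref{line} shows that it is nowhere dense.

Given a Gaussian measure with full support, take for $Z_0$ its Cameron--Martin space, which is dense. By \eqref{line}, the sets $(O\cap W_j)+sh$, $s\in\R$, are pairwise disjoint. By the Cameron--Martin theorem, either all of them are null or none is. They are therefore all null. Countably many balls $O$ cover $W_j$, so $W_j$ is negligible.

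Finally, cover the linearly unstable steady states by the interiors of countably many neighborhoods $\mathcal B$. A datum whose solution converges to such a state belongs to one of the corresponding countably many sets $W_j$. With Theorem~\ref{thm1}, this proves (i) and the negligibility in (ii).

\subsubsection{Global Solutions Are Nowhere Dense.}
Suppose that the data of global solutions are dense in a nonempty open set $O\subset Z_+\cap\{\F<E\}$. We may assume that $\F$ is bounded on $O$. By Theorem~\ref{thm1} and Remark~\ref{levels}, these solutions converge, and their limits have finitely many energies. Choose such a datum $z_0\in O$ whose limit $z_*$ has the least energy. By density and continuous dependence,
\[
\F(S_tz)\ge\F(z_*)\qquad\text{for all }z\in O\text{ and all }t<\Tm(z).
\]
The state $z_*$ is linearly unstable; let $\mathcal B$ and $W$ be given by Lemma~\ref{cone}. Choose $\varepsilon$ so that the $\varepsilon$-ball around $z_*$ lies in $\mathcal B$, and take $\delta$ from Lemma~\ref{trap}. For some $j$, we have $\|S_jz-z_*\|_X<\delta$ for all $z$ near $z_0$. By Lemma~\ref{trap}, all these $z$ belong to $W_j$. This contradicts \eqref{line}. \qed

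\section{Explicit Thresholds: Proof of Theorem~\ref{thm3}}\label{S5}
\subsection{A Priori Estimates}
Let $b$ be the density of a steady state, and let $\Phi_0$ be a conformal embedding of $\Omega$ into a unit sphere. By Hersch's lemma \cite{Her,LY}, there is a M\"obius transformation $T$ of the sphere such that $\Phi=T\circ\Phi_0$ satisfies $\int b\,\Phi=0$. Summing over the components of $\Phi$ and using $|\Phi|=1$, we obtain
\begin{equation}\label{sum}
\sum_iq(\Phi^i)\le\int_\Omega|\nabla\Phi|^2+\gamma|\Omega|-M.
\end{equation}

For a domain, let $\Phi_0$ be the inverse stereographic projection. Then $\int|\nabla\Phi|^2$ is twice the area of $\Phi(\Omega)$, so
\begin{equation}\label{dom}
\int_\Omega|\nabla\Phi|^2<8\pi.
\end{equation}

For the torus we recall the computation behind the bound of Li and Yau \cite{LY}. Put $k=2\pi/L$ and $\Phi_0=2^{-1/2}(e^{ikx_1},e^{ikx_2})\in S^3$, with unit normal $\nu=2^{-1/2}(e^{ikx_1},-e^{ikx_2})$. There is $p\in\R^4$ with $|p|<1$ such that
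\[
|\nabla\Phi|^2=k^2(1-|p|^2)h^{-2},\qquad h=1+p\cdot\Phi_0,
\]
and $T$ is an isometry if $p=0$. We have $\Delta h=-k^2(h-1)$ and $|\nabla h|^2=\frac{k^2}2(|p|^2-(h-1)^2-(p\cdot\nu)^2)$. Therefore
\[
2\Delta\ln h=|\nabla\Phi|^2-k^2+k^2(p\cdot\nu)^2h^{-2}.
\]
Integrating, we find
\begin{equation}\label{tor}
\int_{\T_L^2}|\nabla\Phi|^2\le4\pi^2,\qquad\text{with equality only if }p=0.
\end{equation}

\subsection{Main Proofs}
\subsubsection{Subcritical Case.}
On the torus, the eigenvalues $\sigma$ of the linearization at $z=0$ solve $(\sigma+\lambda)(\tau\sigma+\gamma+\lambda)=A\lambda$, where $\lambda\ge k^2$ runs over the nonzero eigenvalues of $-\Delta$. All of them are negative when $A<\Ac$. Asymptotic stability follows from \cite[Theorem~5.1.1]{Hen}.

\subsubsection{Supercritical Case.}
By \eqref{sum}--\eqref{tor}, every steady state is linearly unstable if $A>\Ac$ on the torus, or if $M\ge\gamma|\Omega|+8\pi$ in a domain. For a disk with $\gamma=0$, Choi and Seo \cite[Lemma~2.1 and Theorem~3.1]{CS} proved that $q$ takes a negative value at every steady state with $M\ge4\pi$. In all three cases, Theorem~\ref{thm2}(ii) applies with $E=\infty$.

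\subsubsection{Critical Case.}
Let $\Omega=\T^2_L$ and $A=\gamma+k^2$. Suppose that $q\ge0$ at some steady state. Then \eqref{sum} and \eqref{tor} force $p=0$ and $q(\Phi^i)=0$ for all $i$. So each $\Phi^i$ minimizes $q$, and $-\Delta\Phi+\gamma\Phi=b\Phi$. Since $-\Delta\Phi=k^2\Phi$, we get $b=A$. Thus all nonconstant steady states are linearly unstable, and Theorem~\ref{thm2}(ii) applies with $E=\F(0)$.

It remains to find small data below this energy. Take
\[
c=\varepsilon(\cos kx_1+\cos kx_2)+\varepsilon^2\cos kx_1\cos kx_2,\qquad b=Me^c\Big/\int e^c.
\]
Expanding in $\varepsilon$ gives
\[
\frac{\F(z)-\F(0)}{L^2}=\tfrac12\,\overline{|\nabla c|^2+\gamma c^2}-A\ln\overline{e^c}=\Big(\frac{k^2}8-\frac{7A}{32}\Big)\varepsilon^4+O(\varepsilon^5).
\]
This is negative for small $\varepsilon>0$, because $A\ge k^2$. \qed

\section{Conclusion}
For the two-dimensional fully parabolic Keller--Segel system, and for masses outside a discrete set, finite-time collapse is the only alternative to convergence. At large mass it is also the typical behavior. On the square torus it becomes typical exactly at the linear instability threshold, as Nanjundiah's picture suggests. Our proofs do not cover the masses excluded by \eqref{NR}, decaying perturbations of a constant state in the whole space, or genericity in dimensions three and higher.

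\appendix
\section{Appendix}
We give here the three proofs postponed in Section~\ref{S3}.

\subsection{Proof of Lemma~\ref{res}}\label{A1}
The argument extends the quantization theory of Brezis--Merle \cite{BM} and Li--Shafrir \cite{LS} to approximate steady states. Suppose that a sequence of states satisfies $\eta_kD_k^5\to0$, where $\eta_k=\int\min\{b_k,1\}$. Put $r_k=\eta_k^{1/5}$, so that $r_kD_k\to0$.

A \emph{profile} is a vague limit $\nu$ on $\R^2$, along a subsequence, of
\[
U_k(y)=s_k^2u_k(x_k+s_ky).
\]
Here the chart is fixed, $x_k$ converges to a point of $\overline{B_1}$, and $0<s_k\le r_k$. Put $V_k=v_k(x_k+s_k\cdot)$ and $\tilde\omega_k=\omega_k(x_k+s_k\cdot)$. By \eqref{chart}, \eqref{rep} and scaling, on every bounded set
\begin{equation}\label{small}
\int U_k|\nabla(\ln U_k-V_k)|^2\lesssim s_k^2D_k\to0,\qquad\|\nabla\tilde\omega_k\|_4\lesssim(s_kD_k)^{1/2}\to0.
\end{equation}
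The identity \eqref{vir} holds for the rescaled functions. So does Lemma~\ref{eps}, with $D$ replaced by $1$.

\emph{Step 1: a profile has no atoms and mass $0$ or $8\pi$, or it is a finite sum of atoms, each of mass at least $8\pi$.}

Let $\Sigma$ be the finite set of atoms of mass at least $\varepsilon_0$. By Lemma~\ref{eps}, $\sqrt{U_k}$ is bounded in $H^1_{\rm loc}(\R^2\setminus\Sigma)$. Hence $U_k\to U$ in $L^p_{\rm loc}(\R^2\setminus\Sigma)$ for all $p<\infty$. Also $\nabla V_k=\nabla\Gamma*U_k+\nabla\tilde\omega_k$ converges weakly in $L^4_{\rm loc}(\R^2\setminus\Sigma)$ to $\nabla V:=\nabla\Gamma*\nu$.

By \eqref{small}, $\nabla U=U\nabla V$. So $U=\kappa e^V$ on the connected set $\R^2\setminus\Sigma$, for some $\kappa\ge0$. If $\Sigma=\emptyset$ and $\kappa>0$, then $-\Delta\ln U=U$ in $\R^2$ and $\int U<\infty$. Every such function has mass $8\pi$, by Chen and Li \cite{ChL}.

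Now let $p\in\Sigma$, and let $B$ be a closed disk centered at $p$ that contains no other point of $\Sigma$. Let $B(y_k,\sigma_k)$ be a disk of least radius carrying mass $\varepsilon_0/2$ of $U_k1_B$. Then $\sigma_k\to0$ and $y_k\to p$. Rescaling around this disk gives a nonzero profile with no atom of mass $\ge\varepsilon_0$, and hence a profile of mass $8\pi$. So $\nu(\{p\})\ge8\pi$. Then $e^V$ is at least a positive multiple of $|y-p|^{-4}$ near $p$, and this forces $\kappa=0$.

\emph{Step 2: the mass of every profile lies in $8\pi\Z$.}

Let $p$ be an atom of mass $m$, with $B$ as above. This time let $B(y_k,\sigma_k)$ be a disk of least radius carrying mass $m-\varepsilon_0/2$ of $U_k1_B$. Again $\sigma_k\to0$ and $y_k\to p$. Translate so that $y_k=0$. Rescaling by $\sigma_k$ gives a profile of mass $m'\in[m-\varepsilon_0/2,m]$, all of whose atoms have mass at most $m-\varepsilon_0/2$.

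We show that $\ell:=m-m'$ is zero. Choose $R_k\to\infty$ and $\rho_k\to0$ slowly enough that $2R_k\sigma_k<\rho_k$ and that, up to mass $o(1)$, $U_k$ is carried by three regions:
\begin{itemize}
\item the core $\{|y|<\sqrt{R_k}\,\sigma_k\}$, of mass $m'+o(1)$;
\item the neck $\{2R_k\sigma_k<|y|<\rho_k\}$, of mass $\ell+o(1)$;
\item the exterior $\{|y|>\sqrt{\rho_k}\}$.
\end{itemize}
Take uniformly Lipschitz fields $\xi_k$ that equal $y$ on the neck and are supported in $\{R_k\sigma_k\le|y|\le2\rho_k\}$. The kernels $K_{\xi_k}$ are uniformly bounded. They equal $1$ on neck--neck pairs, $1+o(1)$ on neck--core pairs, and $o(1)$ on all other pairs from the three regions. So the left side of \eqref{vir} tends to
\[
\frac{\ell^2+2\ell m'}{4\pi}-2\ell.
\]

For the right side, note that $U_k$ has mass less than $\varepsilon_0$ on $B\setminus B_{\sigma_k}$ for large $k$. On each dyadic annulus $\{t<|y|<2t\}$ that meets the support of $\xi_k$, Lemma~\ref{eps} gives $\|U_k\|_2\lesssim t^{-1}$, and hence $\|U_k\|_{4/3}\lesssim t^{-1/2}$. Summing over these annuli,
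\[
\int U_k|\xi_k||\nabla\tilde\omega_k|\lesssim\rho_k^{1/2}\|\nabla\tilde\omega_k\|_{L^4(B_1)}\to0.
\]
The remaining term tends to zero by \eqref{small}. Thus $\ell(\ell+2m'-8\pi)=0$. Since $m'>4\pi$, we get $\ell=0$.

So each atom of mass $m$ produces a profile of total mass $m$ whose atoms are lighter by at least $\varepsilon_0/2$. By Step 1 and induction on $\lceil2m/\varepsilon_0\rceil$, every atom has mass in $8\pi\Z$. Hence so does every profile.

\emph{Step 3: the total mass.}

Call $x\in\Omega$ \emph{heavy} if $\int_{\Omega\cap B(x,r_k)}b_k>\varepsilon_0/2$. The heavy points are covered by a bounded number of disks of radius $2r_k$. Let $\Omega_k$ be the complement of these disks in $\Omega$. Cover $\Omega_k$ by $O(r_k^{-2})$ disks centered in $\Omega_k$, whose radius is a small multiple of $r_k$. Lemma~\ref{eps} then gives $\int_{\Omega_k}b_k^2\lesssim r_k^{-4}$. Therefore
\[
\int_{\Omega_k}b_k\le\eta_k+|\{b_k>1\}|^{1/2}\|b_k\|_{L^2(\Omega_k)}\lesssim\eta_k+\eta_k^{1/2}r_k^{-2}\to0.
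\]
Pass to a subsequence, and group together the heavy disks that stay within $O(r_k)$ of each other. Each group defines a profile with $s_k=r_k$. If the group stays within $O(r_k)$ of $\partial\Omega$, the mass of this profile is twice the limiting mass of the group, because of the reflection. Otherwise the two masses are equal. By Step 2, $M\in4\pi\Z$, and $M\in8\pi\Z$ on the torus. This contradicts \eqref{NR}. \qed

\subsection{Proof of Lemma~\ref{logE}}\label{A2}
\emph{Step 1: small disks carry little more than $8\pi$.} In a chart, fix $x_0\in B_1$. For $\rho\le\frac14$ put
\[
m(\rho)=\int_{B(x_0,\rho)}u,\qquad h(\rho)=\int u\min\Big\{1,\frac\rho{|x-x_0|}\Big\}.
\]
Then $\rho h'=h-m\ge0$. Use \eqref{vir} with $\xi=(x-x_0)\chi(|x-x_0|/\rho)$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. We have $K_\xi=1$ on $B(x_0,\rho)^2$, and $|K_\xi(x,y)|\lesssim\rho/|y-x_0|$ whenever $|y-x_0|>\rho$.

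To bound the right side of \eqref{vir}, we use \eqref{rep}, the exponential integrability of $H^1$ functions, and $st\le s\ln_+s+e^t$. They give $\int_{B_2}u|\nabla\omega|\lesssim\sqrt D\,\Ent$. Hence
\[
\frac m{4\pi}(m-8\pi)\lesssim\rho h'+\rho D\Ent.
\]
It follows that $\alpha(h-8\pi)\le\rho h'+C\rho D\Ent$ for a constant $\alpha\in(0,1)$. Equivalently,
\[
\big(\rho^{-\alpha}(h-8\pi)\big)'\ge-CD\Ent\rho^{-\alpha}.
\]
Integrating from $\rho$ to $\frac14$, we obtain
\begin{equation}\label{mass}
m(\rho)\le h(\rho)\le8\pi+CD\Ent\rho^\alpha.
\end{equation}

\emph{Step 2: localization of \eqref{HLS}.} Let $G$ be the mean-zero Green function of $-\Delta$ on $\Omega$. Minimizing over $c$ gives
\begin{equation}\label{green}
\F\ge\int b\ln b-\frac12\iint G(x,y)b(x)b(y).
\end{equation}
For $x,y\in B_1$, we have $G=\Gamma(x-y)+O(1)$ in an interior chart. In a boundary chart, reflection gives $G=\Gamma(x-y)+\Gamma(x-y^*)+O(1)$.

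Choose $\rho$ comparable to $\kappa(D\Ent)^{-2/\alpha}$, with $\kappa$ a small constant; on the torus, let $\rho$ divide $L$. Cut $\Omega$ into cells $Q$ by a square grid of side $\rho$, translated uniformly at random. Two points at distance $t$ lie in different cells with probability at most $\min\{1,2t/\rho\}$. Since $G\lesssim1+\ln_+(1/t)$, there is a translation for which such pairs contribute at most $C\ln(1/\rho)$ to the double integral in \eqref{green}.

Each cell lies in the image of $B_1$ under some chart. If that is a boundary chart and the cell comes within $\rho$ of the axis, apply \eqref{HLS} to $u1_{Q\cup Q^*}$. In every other case apply it to $u1_Q$; the reflected kernel, if present, is then at most $C\ln(1/\rho)$.

In each case the function is supported in a disk of radius $C\rho$. By \eqref{mass}, its mass is at most $8\pi(1+1/\Ent)$ when $\kappa$ is small. Hence
\[
\frac12\iint_{Q\times Q}G(x,y)b(x)b(y)\le\Big(1+\frac1\Ent\Big)\int_Qb\ln_+b+C\ln\frac1\rho\int_Qb.
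\]
Summing over the cells and using \eqref{green}, we get $-\F\lesssim\ln(1/\rho)\lesssim\ln(D\Ent)$. \qed

\subsection{Proof of Lemma~\ref{trap}}\label{A3}
Here constants may depend on $z_*$. Put $b_c=Me^c/\int e^c$. Then
\[
\F=\mathcal J(c)+\int b\ln\frac b{b_c},\qquad\mathcal J(c)=\frac12\int(|\nabla c|^2+\gamma c^2)-M\ln\int e^c+M\ln M.
\]
By \eqref{Sob}, $\mathcal J$ is real analytic on the Hilbert space of mean-zero $H^1$ functions. Its Hessian at the critical point $c_*$ is an isomorphism plus a compact operator. Under these conditions the \L ojasiewicz--Simon inequality \cite{Si,Ch} gives $\theta\in(0,\frac12]$ such that, near $c_*$,
\[
|\mathcal J(c)-\mathcal J(c_*)|^{1-\theta}\lesssim\|\mathcal J'(c)\|_{(H^1)^*}.
\]

Near $z_*$ in $X$, the functions $b$ and $b_c$ are bounded above and below by positive constants. The ratio $b/b_c$ has mean one with respect to $b_c$, and its gradient is $(b/b_c)\nabla\mu$. So Poincar\'e's inequality gives
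\[
0\le\int b\ln\frac b{b_c}\lesssim\|b-b_c\|_2^2\lesssim\D.
\]
Since $\mathcal J'(c)=b-b_c-r$, we conclude that
\[
|\F(z)-\F(z_*)|^{1-\theta}\lesssim\sqrt\D\qquad\text{for }\|z-z_*\|_X\le\varepsilon,
\]
provided $\varepsilon$ is small. This proves the first assertion.

Now consider a solution with $\F\ge\F(z_*)$. If equality holds at some time, the solution is stationary from then on. Before that, and as long as it stays in the $\varepsilon$-ball,
\[
\|\partial_tn\|_{(H^1)^*}+\|\partial_tc\|_2\lesssim\sqrt\D\lesssim-\frac d{dt}\big(\F-\F(z_*)\big)^\theta.
\]
So its displacement in $(H^1)^*\times L^2$ is at most $C(\F(z_0)-\F(z_*))^\theta$, which tends to zero with $\delta$.

For small $\delta$, continuous dependence keeps the solution within $\varepsilon/2$ of $z_*$ for $t\le1$. For $t\ge1$, Lemma~\ref{LWP}(ii) bounds it in $C^4$ while it remains in the $\varepsilon$-ball. Interpolation with the displacement bound then keeps it within $\varepsilon/2$ of $z_*$ in $X$. It therefore never leaves the ball. \qed

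\end{document}
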